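\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\def\acl{\mathrm{acl}}
\def\tp{\mathrm{tp}}
\def\stp{\mathrm{stp}}
\def\Aut{\mathrm{Aut}}
\def\dep{\mathrm{dp}}
\def\rk{\mathrm{rk}}
\def\C{\mathfrak C}
\def\cont{\mathfrak c}
\def\B{\mathbb B}
\def\P{\mathcal P}
\def\Q{\mathcal Q}
\def\D{\mathcal D}
\def\dom{\vartriangleleft}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{quest}{Question}

\title{The main gap for $\aleph_1$-saturated models}
\author{Claude}
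\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The main gap is proved for the $\aleph_1$-saturated models of an arbitrary countable complete theory, which solves a problem of Shelah. If the theory is stable, has NDOP and is shallow, then every such model is prime over a well-founded independent tree of models of size at most continuum. Otherwise there are $2^\lambda$ such models in every large cardinality $\lambda=\lambda^{\aleph_0}$. No regular types are used. Instead, it is shown that the orthogonality classes below a stationary type form a complete Boolean algebra and that, for a countable theory with NDOP, this algebra is fixed pointwise by every automorphism fixing the type.
\end{abstract}

\maketitle

\section{Introduction}

The main gap is the principle that a natural class of models either has as many members as possible, or else its members are built from small models along a well-founded tree, so that there are few of them. Shelah established it for the models of a countable theory and for the $\aleph_\epsilon$-saturated models of a superstable theory \cite{Sh}; see also \cite{HM}. In both cases the tree is obtained by choosing bases for regular types.

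An unsuperstable theory always has many models, but its $\aleph_1$-saturated models may well be classifiable. Shelah asked for a proof of the main gap for this class \cite[Question 4.1(1)]{Sh702}, and the problem is recorded as open in \cite{ShAEC}. Unstable theories and theories with the dimensional order property (DOP) have many $\aleph_1$-saturated models, so the problem concerns stable theories with NDOP. The obstacle is that a type may be orthogonal to all regular types. Hart, Pillay and Starchenko \cite{HPS} settled the one-based case, and Hern\'andez \cite{Her} advanced the theory of types in the strictly stable setting. Laskowski and Shelah decomposed the large saturated models of countable shallow theories with NDOP \cite{LS1}, and found abelian groups when regular types are missing \cite{LS2}. Palac\'in and Shelah \cite{PS} introduced flat theories in search of a class beyond superstability with enough regular types.

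In this paper we solve the problem for all countable theories (Theorem \ref{T:Gap}). If $T$ is stable, has NDOP and is shallow, then it has at most $\beth_{d+1}(|\alpha|+2^{\aleph_0})$ many $\aleph_1$-saturated models of cardinality $\aleph_\alpha$, for a fixed ordinal $d<(2^{\aleph_0})^+$. In every other case it has $2^\lambda$ of them in each cardinality $\lambda=\lambda^{\aleph_0}>(2^{\aleph_0})^+$.

The proof replaces regular types by a Boolean algebra. In Section 2 we write $q\le p$ when everything orthogonal to $p$ is orthogonal to $q$, and show that in any countable stable theory the classes below $p$ form a complete Boolean algebra $\B(p)$. In a superstable theory its atoms are the regular types non-orthogonal to $p$. In general it may have no atoms, and then nothing obvious prevents its elements from depending on parameters that are invisible over the base of $p$.

The third section contains the key result, Theorem \ref{T:Rigid}: under NDOP this does not happen. From a class moved by an automorphism we produce classes with many pairwise orthogonal conjugates. We then pass to such classes again and again while keeping more and more of a type fixed. The limit is a non-algebraic type which contradicts the infinitary form of NDOP proved in \cite{LS1}.

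In Section 4 we show that a class can be exhausted inside a model by a single Morley sequence; this takes the place of a basis for a regular type. Finally, the last section defines depth and proves both halves of the main gap.

Some ideas come from elsewhere. The splitting into classes of homogeneous dimension parallels the dimension theory of injective modules \cite{GB}, and the absorption arguments are forms of the Eilenberg swindle. The limit construction of Section 3 resembles Ziegler's construction of indecomposable pure-injective modules \cite{Zie}, and Lemma \ref{L:Coin} is von Neumann's trick for simulating a fair coin.

\section{Orthogonality without regular types}

Until Subsection \ref{S:Gap}, the theory $T$ is countable, complete and stable, and we work in its monster model $\C=\C^{\rm eq}$. We put $\cont=2^{\aleph_0}$.

\subsection{Conventions and standard facts}
By a \emph{model} we always mean an $\aleph_1$-saturated one, and \emph{prime} refers to this class. We write $M[X]$ for a prime model over $M\cup X$. \emph{Tuples} are countable. A \emph{type} is a complete global type in countably many variables, and $\stp(a/A)$ is identified with its global non-forking extension. A type $p$ is \emph{based on} $A$ if it does not fork over $A$, and $p|A$ is its restriction to $\acl(A)$. We write $p\perp A$ if $p$ is orthogonal to every type based on $A$, and $p\perp\tp(X/M)$ if $p\perp\tp(b/M)$ for all tuples $b$ from $X$. We call $\tp(b/X)$ \emph{isolated} if it is implied by its restriction to a countable subset of $X$.

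A set $X$ \emph{dominates} $Y$ over $A$ if $C\ind_AX$ always implies $C\ind_AY$. For $X\subseteq Y$, this is unaffected by non-forking extension or restriction of the base. If the sets $X_i$ are independent over $A$ and $X_i$ dominates $Y_i\supseteq X_i$, then the $Y_i$ are independent and $\bigcup X_i$ dominates $\bigcup Y_i$.

Local character is used in two forms. The type of a tuple has no forking chain of length $\omega_1$. Given a set $B$ and an $A$-independent family of tuples, the family becomes independent from $B$ over $A$ after discarding at most $|B|+\aleph_0$ members.

The next two facts can be found in \cite[Chapters IV, V and X]{Sh}; see also \cite[Chapter 1]{Pil}.

\begin{fact}\label{F:Orth}
\begin{enumerate}
\item A type orthogonal to each $p_i$ is orthogonal to their product. If the $p_i$ are pairwise orthogonal and based on $A$, then any realizations of the $p_i|A$ are independent over $A$, and every type is orthogonal to all but countably many $p_i$.
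\item Types $p,q$ based on a model $M$ are orthogonal if and only if $a\ind_Mb$ for all $a\models p|M$ and $b\models q|M$.
\item Let $p$ be based on $B\supseteq A$. If $p\perp A$ and $B\ind_AC$, then $p\perp AC$. If $\sigma\in\Aut(\C/\acl(A))$ and $\sigma B\ind_AB$, then $p\perp A$ if and only if $p\perp\sigma p$.
\end{enumerate}
\end{fact}

\begin{fact}\label{F:Prime}
\begin{enumerate}
\item Over any set $X$ there is a prime model. It is unique up to $X$-isomorphism and has size at most $(|X|+2)^{\aleph_0}$. A model $N\supseteq X$ is prime over $X$ if and only if all its tuples have isolated types over $X$ and it contains no $X$-indiscernible set of size $\aleph_2$.
\item If $\tp(b/MX)$ is isolated, then $X$ dominates $Xb$ over $M$, and $\tp(b/MXC)$ is isolated whenever $C\ind_MX$. If $X$ is countable and dominates $Xb$ over $M$, then $\tp(b/MX)$ is isolated.
\item If the sets $X_i$ are independent over $M$, then a prime model over $\bigcup_iM[X_i]$ is prime over $M\cup\bigcup_iX_i$. In the case of two sets, so is $M[X_0][X_1]$.
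\item Write $q\dom p$ if $q|M$ is realized in $M[a]$, where $a\models p|M$. This does not depend on the model $M$ on which $p$ and $q$ are based. If it holds, there is a countable $A\subseteq M$ such that every $a\models p|A$ dominates $ab$ over $A$ for some $b\models q|A$.
\end{enumerate}
\end{fact}

When we write $b\in M[X]$, we mean that $b$ lies in some prime model over $MX$, that is, that $\tp(b/MX)$ is isolated.

\subsection{The Boolean algebra of a type}

\begin{defn}
We write $q\le p$ if every type orthogonal to $p$ is orthogonal to $q$. If moreover $q$ is non-algebraic, it is a \emph{piece} of $p$. Two types are \emph{equivalent} if each is below the other, and the equivalence classes are called \emph{classes}. For a family $\Q$ of types, $\Q^\perp$ consists of the types orthogonal to all its members. The family is \emph{dense} if all types in $\Q^\perp$ are algebraic.
\end{defn}

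By Fact \ref{F:Orth}, $q\dom p$ implies $q\le p$, and a countable product is the least upper bound of its factors.

\begin{lemma}\label{L:Dense}
Let $\Q$ be dense and invariant over a countable subset $A$ of a model $M$. If $r\not\perp M$, then $r$ is non-orthogonal to a member of $\Q$ based on $M$.
\end{lemma}
\begin{proof}
Choose a type $s$ based on $M$, a countable set $C$ on which $r$ and $s$ are based, and $e\models r|C$, $d\models s|C$ which are dependent over $C$. Enlarging $A$ and $C$, we may assume that $A=\acl(A)\subseteq C$, that $s$ is based on $A$ and that $C\ind_AM$.

We build a continuous chain of countable sets $B_i$ with $B_0=A$. If $d\notin\acl(B_i)$, then $\stp(d/B_i)$ is non-orthogonal to some member of $\Q$. By invariance we find $q_i\in\Q$, based on a countable $B_i'\supseteq B_i$ with $B_i'\ind_{B_i}d$, and $c_i\models q_i|B_i'$ which forks with $d$ over $B_i'$. Set $B_{i+1}=B_i'c_i$. At some countable stage $\delta$ we get $d\in\acl(B_\delta)$. We may assume $B_\delta\ind_{Ad}Ce$, whence $B_\delta\ind_AC$.

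Suppose that $r\perp q_i$ for all $i$. We show inductively that $e\ind_CB_i$. From $B_i'\ind_{B_i}d$ and $B_i'\ind_{B_id}Ce$ we get $B_i'\ind_{B_i}Ce$, so $e\models r|CB_i'$. Also $c_i\models q_i|CB_i'$, so $e\ind_CB_{i+1}$ by orthogonality. In the end $e\ind_Cd$, a contradiction.

Thus $r\not\perp q_i$ for some $i$. A realization of $\tp(B_i'/A)$ in $M$ has the same type over $\acl(C)$ as $B_i'$, and the corresponding conjugate of $q_i$ is as required.
\end{proof}

\begin{lemma}\label{L:Dom}
Let $(q_i)_{i\in I}$ be types based on a model $M$, possibly with repetitions. Suppose that every type not orthogonal to $M$ is non-orthogonal to $q_i$ for uncountably many $i$. Then for every $q$ based on $M$ there is a countable $I_0\subseteq I$ such that $q\dom\bigotimes_{i\in I_0}q_i$ and $q_i\not\perp q$ for all $i\in I_0$.
\end{lemma}
\begin{proof}
Let $b\models q|M$. By local character there are a countable $J\subseteq I$ and an $M$-independent family $\bar c$ of realizations of the $q_i|M$, $i\in J$, such that for $i\notin J$ no realization of $q_i|M\bar c$ forks with $b$ over $M\bar c$. Take $M'=M[\bar c]$ inside $M''=M[\bar cb]$.

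If $i\notin J$ and $c\models q_i|M'$, then $c\ind_M\bar cb$, so $c\ind_MM''$ and $c\ind_{M'}b$. Hence $\tp(b/M')$ is orthogonal to $q_i$ for all $i\notin J$, and therefore to $M$. Now $C\ind_M\bar c$ implies $C\ind_MM'$ and then $C\ind_{M'}b$. So $\bar c$ dominates $\bar cb$ over $M$, that is, $b\in M[\bar c]$.

Split $\bar c$ as $\bar c_0\bar c_1$, where $\bar c_1$ collects the realizations of the types orthogonal to $q$. Then $b\in M[\bar c_1][\bar c_0]$, and both $b$ and $\bar c_0$ are independent from $M[\bar c_1]$ over $M$. Thus $q\dom\tp(\bar c_0/M)$.
\end{proof}

\begin{cor}\label{C:Meet}
\begin{enumerate}
\item If $q\le p$, then $q\dom p^{(\omega)}$.
\item Any two non-orthogonal types have a common piece.
\end{enumerate}
\end{cor}
\begin{proof}
Let $p$ and $q$ be based on $M$. By Lemma \ref{L:Dense}, if $\Q$ is dense and invariant over a countable subset of $M$, then Lemma \ref{L:Dom} applies to the members of $\Q$ based on $M$, each repeated uncountably often.

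For (1) take $\Q=\{p\}\cup\{p\}^\perp$; its only member which can be non-orthogonal to $q$ is $p$. For (2), if $p$ and $q$ have no common piece, then $\Q=\{p\}^\perp\cup\{q\}^\perp$ is dense. So $q$ is dominated by a product of types orthogonal to $p$, and $q\perp p$.
\end{proof}

\begin{prop}\label{P:Bool}
The classes of the types $q\le p$ form a complete Boolean algebra $\B(p)$ with the countable chain condition. Two classes are disjoint if and only if they are orthogonal, and countable joins are given by products. Moreover, a class which is invariant over a model $M$ contains a type based on $M$.
\end{prop}
\begin{proof}
By Corollary \ref{C:Meet}(2), two pieces of $p$ are incompatible if and only if they are orthogonal. If $t\not\le t'$, some $v\perp t'$ is non-orthogonal to $t$, and a common piece of $v$ and $t$ is a piece of $t$ orthogonal to $t'$. So the classes of pieces form a separative partial order, whose antichains are countable by Fact \ref{F:Orth}(1). Every element of its Boolean completion is the join of a countable antichain, and is represented by the corresponding product.

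For the last statement, let $t_C$ be a member of the class, based on a countable algebraically closed set $C$. Choose a countable algebraically closed $A\subseteq M$ with $C\ind_AM$. Let $C'\subseteq M$ realize $\tp(C/A)$ and let $C''\equiv_MC$ with $C''\ind_MC$. Then $t_{C''}$ is equivalent to $t_C$. Since $C''C'\equiv_AC''C$, it is also equivalent to $t_{C'}$.
\end{proof}

We often confuse a type with its class. For a family $\P$, we denote by $p\setminus\P$ the join of the pieces of $p$ lying in $\P^\perp$. It is the largest class below $p$ which is orthogonal to $\P$. If $p$ is based on $M$ and $\P$ is $M$-invariant, then $p\setminus\P$ may be taken based on $M$.

\section{Rigidity in theories with NDOP}

Recall that $T$ has \emph{NDOP} if, whenever two models $N_0,N_1$ are independent over a common submodel, every non-algebraic type based on a prime model over $N_0\cup N_1$ is non-orthogonal to $N_0$ or to $N_1$. Laskowski and Shelah \cite{LS1} proved that for countable theories this implies $\mu$-NDOP for every $\mu$, that is:

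\begin{fact}\label{F:NDOP}
Suppose that $T$ has NDOP, and let $(N_i)_{i\in I}$ be any non-empty family of models which is independent over a common submodel. Then every non-algebraic type based on a prime model over $\bigcup_iN_i$ is non-orthogonal to some $N_i$.
\end{fact}

\subsection{Local lemmas}
In this subsection NDOP is not needed, and $x,x',y,z$ are finite tuples of variables. For a finite set $\Delta$ of formulas $\delta(x,y)$, the \emph{$\Delta$-type} of a type $s(x)$ is its restriction to the instances of these formulas over $\C$.

\begin{lemma}\label{L:Weight}
For each formula $\delta(x,y)$ there is a natural number $w(\delta)$ with the following property. If $a\models s|M$, where $s$ is based on the model $M$, and $(b_i)_{i<w(\delta)}$ is $M$-independent, then for some $i$ we have $\models\delta(a,b_i)$ if and only if $\delta(x,b_i)\in s$.
\end{lemma}
\begin{proof}
Suppose that $\delta(a,b_i)$ holds and $\neg\delta(x,b_i)\in s$ for all $i<n$. Let $a_j$ realize the non-forking extension of $\tp(a/Mb_{\le j})$ to $Mb_{<n}$. For $i>j$ we have $a_j\ind_Mb_i$. So $\delta(a_j,b_i)$ holds if and only if $i\le j$, and stability bounds $n$. The same applies to $\neg\delta$.
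\end{proof}

Put $w(\Delta)=\sum_{\delta\in\Delta}w(\delta)$. The next lemma says that a $\Delta$-type can be concentrated on boundedly many parts of any finite partition.

\begin{lemma}\label{L:Thin}
Let $(u_i)_{i\in I}$ be a finite family of pairwise orthogonal types, and write $u_S=\bigotimes_{i\in S}u_i$. If $s(x)\le u_I$ and $\Delta$ is finite, then there are $S\subseteq I$ with $|S|\le w(\Delta)$ and a type $s'\le u_S$ with the same $\Delta$-type as $s$.
\end{lemma}
\begin{proof}
Take $S$ minimal such that some $s'\le u_S$ has the $\Delta$-type of $s$. Let $s'$ and all $u_i$ be based on $M$, and let $a\models s'|M$.

Fix $i\in S$ and put $v=u_{S\setminus\{i\}}$. We build a chain of models $M_j$ with $M_0=M$, taking a prime model over the union at limit stages. If $r_j=\tp(a/M_j)$ is not below $v$, then $q_j=r_j\setminus\{v\}$ is a piece of $r_j$, which we take based on $M_j$. Choose $c_j\models q_j|M_j$ forking with $a$ over $M_j$ and set $M_{j+1}=M_j[c_j]$. The construction stops at a model $M^*$ with $\tp(a/M^*)\le v$. By induction on $j$, every realization of $v|M$ is independent from $M_j$ over $M$. So $v\perp\tp(M^*/M)$.

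By minimality of $S$, the $\Delta$-types of $\tp(a/M^*)$ and $s'$ differ. Both are definable over $M^*$, so there are $\delta_i\in\Delta$ and $b_i\in M^*$ such that $\delta_i(a,b_i)$ has the truth value opposite to the one given by $s'$.

Let $v_i=\tp(b_i/M)\setminus\{u_S\}$, based on $M$. Since $\tp(b_i/M)\perp v$, every piece of $\tp(b_i/M)$ is below $v_i$ or non-orthogonal to $u_i$. Hence $\tp(b_i/M)\le u_i\otimes v_i$. By Corollary \ref{C:Meet}(1) we have $b_i\in M[e_if_i]$ for some $e_i\models u_i^{(\omega)}|M$ and $f_i\models v_i^{(\omega)}|M$.

Conjugating over $Ma$, we may assume that the tuples $b_ie_if_i$, for $i\in S$, are independent over $Ma$. As $v_i\perp s'$, each $f_i$ is independent from $a$ over $M$, and so the $f_i$ are independent over $M$. By orthogonality, all the $e_i$ and $f_i$ together are independent over $M$. By domination, so are the $b_i$. Now Lemma \ref{L:Weight} gives $|S|\le w(\Delta)$.
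\end{proof}

\begin{defn}
Given $\delta(x,x',z)$, a pair of types $(s(x),s'(x'))$ is \emph{$\delta$-free} if, for every model $M$ on which both are based and every $m\in M$, the truth value of $\delta(a,a',m)$ is the same for all $a\models s|M$ and $a'\models s'|M$.
\end{defn}

Thus $s\perp s'$ if and only if $(s,s')$ is $\delta$-free for every $\delta$. A witness to the failure of $\delta$-freeness can be transferred to any larger model by non-forking extension. Below, $w(\delta)$ refers to $\delta$ as a formula in $x'$ with parameter variables $xz$.

\begin{lemma}\label{L:Free}
\begin{enumerate}
\item If $(s,s')$ is $\delta$-free, there is a finite $\Delta$ such that $(q,q')$ is $\delta$-free whenever $q,q'$ have the same $\Delta$-types as $s,s'$, respectively.
\item If $(s_i)_{i<w(\delta)}$ are pairwise orthogonal, then for every $s'$ some pair $(s_i,s')$ is $\delta$-free.
\end{enumerate}
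\end{lemma}
\begin{proof}
(1) Let $s,s'$ be based on a countable $B=\acl(B)$. By definability of types, a partial type $\Sigma(x,x',z)$ over $B$ expresses that $x$ and $x'$ realize the restrictions of $s$ and $s'$ to $Bz$. Any realizations of these restrictions also realize $s|M$ and $s'|M$ for a suitable model $M$ containing $B$ and the value of $z$. Hence
$$\Sigma(x_0,x_0',z)\cup\Sigma(x_1,x_1',z)\vdash\delta(x_0,x_0',z)\leftrightarrow\delta(x_1,x_1',z).$$
By compactness, the definitions of finitely many formulas suffice, and we take these formulas as $\Delta$. The implication then shows that $(q,q')$ has no witness over a model containing $B$, and hence none at all.

(2) Otherwise we find a single model $M$, a realization $a'\models s'|M$, parameters $m_i\in M$ and $a_i\models s_i|M$ such that $\delta(a_i,a',m_i)$ has the truth value opposite to the one given by $s'$. The $a_i$ are independent over $M$ by orthogonality, contradicting Lemma \ref{L:Weight}.
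\end{proof}

\subsection{The rigidity theorem}
If $p$ is based on $A=\acl(A)$, then $\Aut(\C/A)$ acts on $\B(p)$. We first put a non-trivial action into a symmetric form.

\begin{lemma}\label{L:Coin}
Let $p$ be based on a countable $A=\acl(A)$, and suppose that $\Aut(\C/A)$ moves some element of $\B(p)$. Then there are a non-zero $A$-invariant $u\in\B(p)$, a tuple $c$, and a partition $u=u^0(c)\vee u^1(c)$ into two $Ac$-invariant classes which are exchanged by an automorphism over $A$ permuting the entries of $c$.
\end{lemma}
\begin{proof}
Let $t(b)\in\B(p)$ be invariant over $Ab$ but not over $A$. If $b'\equiv_Ab$ and $b'\ind_Ab$, then $t(b')\neq t(b)$; for otherwise any two conjugates could be compared with a third one independent from both. Take a Morley sequence $(b_ib_i')_{i<\omega_1}$ of such independent pairs, and let $v_i\ne0$ be the symmetric difference of $t(b_i)$ and $t(b_i')$.

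By the chain condition there is $\gamma<\omega_1$ such that $u=\bigvee_{i<\gamma}v_i$ is above all the $v_i$. Let $c=(b_ib_i')_{i<\gamma}$. Every conjugate of $v_0$ whose parameters are independent from $c$ is below $u$. So two conjugates of $u$ with independent parameters are below each other, and $u$ is $A$-invariant. Put
$$u^0(c)=\bigvee_{i<\gamma}\Big(t(b_i)\wedge\neg t(b_i')\wedge\neg\bigvee_{j<i}v_j\Big),$$
and define $u^1(c)$ in the same way with $b_i$ and $b_i'$ interchanged. These two classes partition $u$. They are exchanged by any automorphism over $A$ which swaps $b_i$ and $b_i'$ for every $i<\gamma$.
\end{proof}

\begin{theorem}\label{T:Rigid}
Suppose that $T$ has NDOP. If $p$ is based on $A=\acl(A)$, then $\Aut(\C/A)$ fixes every element of $\B(p)$.
\end{theorem}
\begin{proof}
Suppose not. We may assume that $A$ is countable; let $u$ and $c$ be as in Lemma \ref{L:Coin}. If $\bar c=(c_i)_{i<m}$ is a Morley sequence in $\tp(c/A)$ over a model $M\supseteq A$, then the classes
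$$u_\eta=\bigwedge_{i<m}u^{\eta(i)}(c_i),\qquad\eta\in(\mathbb Z/2)^m,$$
partition $u$. The swap can be performed in each $c_i$ separately without changing the type of $\bar c$ over $M$. So for each $g\in(\mathbb Z/2)^m$ there is $\sigma_g\in\Aut(\C/M)$ with $\sigma_g(u_\eta)=u_{\eta+g}$ for all $\eta$.

Fix a model $M_0\supseteq A$. By Proposition \ref{P:Bool}, the class $u$ contains a type based on $M_0$. Restricting it to a suitable variable $x$, we get a piece $s_0(x)$ of $u$ based on $M_0$. Let $\Delta_0=\{x=y\}$. Enumerate as $(n_k,\delta_k)_{k<\omega}$, with $n_k\le k$, all pairs consisting of a natural number and a formula $\delta(x,x',z)$, where $x'$ has the sort of $x$.

We construct increasing models $M_k$, models $N_k$, types $s_k(x)\le u$ based on $M_k$, and increasing finite sets $\Delta_k$ whose union contains all formulas in $x$, such that:
\begin{itemize}
\item[(a)] $M_0\subseteq N_k$, $N_k\ind_{M_0}M_k$, and $M_{k+1}$ is prime over $M_k\cup N_k$;
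\item[(b)] $s_{k+1}$ has the same $\Delta_k$-type as $s_k$;
\item[(c)] if $\tau\in\Aut(\C/M_{n_k})$ satisfies $\tau M_{k+1}\ind_{M_{n_k}}M_{k+1}$, and $q$ has the same $\Delta_{k+1}$-type as $s_{k+1}$, then $(q,\tau q)$ is $\delta_k$-free.
\end{itemize}

Given $M_k$, $s_k$ and $\Delta_k$, choose $m$ with $2^m>w(\delta_k)\,w(\Delta_k)^2$ and take $\bar c$ as above, Morley over $M_k$. Put $N_k=M_0[\bar c]$ and choose $M_{k+1}$ as in (a). Lemma \ref{L:Thin} yields $S\subseteq(\mathbb Z/2)^m$ with $|S|\le w(\Delta_k)$ and a type $s_{k+1}\le\bigvee_{\eta\in S}u_\eta$ satisfying (b). These properties are preserved by the automorphisms fixing $A\bar c$ and a countable algebraically closed base of $s_k$ inside $M_k$. So, by saturation, we may take $s_{k+1}$ based on $M_{k+1}$.

A translate of $S$ meets at most $|S|^2$ translates of $S$. Hence there are $g_i$, for $i<w(\delta_k)$, such that the sets $S+g_i$ are pairwise disjoint. The types $\sigma_{g_i}s_{k+1}$ are then pairwise orthogonal conjugates of $s_{k+1}$ over $M_k$. Choose $\tau$ as in (c), with $\tau M_{k+1}$ also independent over $M_{n_k}$ from all the $\sigma_{g_i}M_{k+1}$. By Lemma \ref{L:Free}(2), one of the pairs $(\sigma_{g_i}s_{k+1},\tau s_{k+1})$ is $\delta_k$-free. By stationarity, it is conjugate to $(s_{k+1},\tau's_{k+1})$ for every $\tau'$ as in (c). Lemma \ref{L:Free}(1) therefore provides a finite $\Delta_{k+1}$ satisfying (c), and we enlarge it to contain $\Delta_k$ and the $k$-th formula in $x$. This completes the construction.

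By (b), there is a global type $q(x)$ which has the same $\Delta_k$-type as $s_k$ for every $k$. It is non-algebraic by the choice of $\Delta_0$, and it is definable over $M_\omega=\bigcup_kM_k$. Fix $n$, and take $\tau\in\Aut(\C/M_n)$ with $\tau M_\omega\ind_{M_n}M_\omega$. By (c), the pair $(q,\tau q)$ is $\delta$-free for every $\delta$. So $q\perp\tau q$, and $q\perp M_n$ by Fact \ref{F:Orth}(3). In particular, $q$ is orthogonal to every $N_k$.

On the other hand, the $N_k$ are independent over $M_0$, and $M_{k+1}$ is prime over $\bigcup_{j\le k}N_j$ by Fact \ref{F:Prime}(3). By Fact \ref{F:Prime}(2), every tuple of $M_\omega$ has an isolated type over $\bigcup_{k<\omega}N_k$. Thus $q$ is based on a prime model over this union, which contradicts Fact \ref{F:NDOP}.
\end{proof}

Combining this with Proposition \ref{P:Bool} and Corollary \ref{C:Meet}(2), we obtain:

\begin{cor}\label{C:Base}
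Suppose that $T$ has NDOP. Every piece of a type based on a model $M$ is equivalent to a type based on $M$. Every type which is not orthogonal to $M$ has a piece based on $M$.
\end{cor}

\section{Bases for orthogonality classes}

Throughout this section $T$ has NDOP. Pieces of a type based on a model are always taken to be based on that model.

\subsection{Exhausting a class}
Let $p$ be non-algebraic and based on $X\subseteq N$, where $X$ is a model or a countable set. We define $\dim(p,N/X)=|I|+\aleph_0$, where $I\subseteq N$ is a maximal Morley sequence in $p$ over $X$. By local character this does not depend on $I$. For countable $X$ it is uncountable and does not depend on $X$, and we write $\dim(p,N)$.

Passing to a piece cannot decrease the dimension. To see this, cut an uncountable Morley sequence into countable blocks and use Corollary \ref{C:Meet}(1) and Fact \ref{F:Prime}(4). Also, the dimension of a countable product of pairwise orthogonal types is the least dimension of a factor.

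A \emph{prime chain} is a chain of models in which $M_{i+1}=M_i[b_i]$ for a tuple $b_i$, and $M_i$ is prime over $\bigcup_{j<i}M_j$ for limit $i$.

\begin{lemma}\label{L:Gen}
In a prime chain, $M_i$ is dominated over $M_0$ by a subset of $M_i$ of size at most $|i|+\aleph_0$.
\end{lemma}
\begin{proof}
Write $M=M_0$. At limit stages we take the union of the dominating sets. Suppose that $B\subseteq M_i$ dominates $M_i$, and let $b=b_i$. By local character there is a tuple $e\ind_MM_i$ such that $C\ind_MM_ie$ always implies $C\ind_MM_ieb$. Choose a countable $A\subseteq M_i$ with $be\ind_{MA}M_i$. We claim that $BAb$ dominates $M_{i+1}$.

Let $C\ind_MBAb$. Conjugating $e$ over $M_ib$, we may assume $e\ind_{M_ib}C$. Then $e\ind_{MAb}M_iC$, so $C\ind_MBAbe$. It follows that $Ce\ind_MB$, hence $Ce\ind_MM_i$ and $C\ind_MM_ie$. By the choice of $e$ we get $C\ind_MM_ib$, and so $C\ind_MM_{i+1}$.
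\end{proof}

\begin{lemma}\label{L:Bound}
Let $p$ be based on $M\subseteq N$ and let $\mu$ be uncountable. Suppose that $\dim(q,N/M)\le\mu$ for every piece $q$ of $p$. Then there is a model $M\subseteq M'\subseteq N$, dominated over $M$ by a subset of size at most $\mu$, such that $p\perp\tp(N/M')$.
\end{lemma}
\begin{proof}
Otherwise, by Lemma \ref{L:Gen}, there is a prime chain $(M_i)_{i<\mu^+}$ inside $N$, starting at $M$, with $s_i=\tp(b_i/M_i)\not\perp p$ for all $i$. If $i$ has cofinality $\omega_1$, then $M_i=\bigcup_{j<i}M_j$, and so $s_i$ is based on an earlier model. By Fodor's lemma there are $j$ and a set $Z\subseteq\mu^+\setminus j$ of size $\mu^+$ such that $s_i$ is based on $M_j$ for all $i\in Z$. Thus $(b_i)_{i\in Z}$ is independent over $M_j$.

Call an element of $\B(p)$ \emph{rare} if it is non-orthogonal to $s_i$ for at most $\mu$ many $i\in Z$. The join of the rare elements is a countable join, hence rare. As $p$ is not rare, it has a piece $q$ none of whose pieces is rare.

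Let $Z'\subseteq Z$ with $|Z\setminus Z'|\le\mu$. Consider the family consisting of the $s_i$ for $i\in Z'$, together with uncountably many repetitions of each type based on $M_j$ and orthogonal to $q$. If $r\not\perp M_j$, then $r$ has a piece based on $M_j$. Either this piece is orthogonal to $q$, or $r$ and $q$ have a common piece, and then $r\not\perp s_i$ for $\mu^+$ many $i$. So Lemma \ref{L:Dom} applies, and $q\dom\bigotimes_{i\in I_0}s_i$ for some countable $I_0\subseteq Z'$.

We thus find $\mu^+$ pairwise disjoint sets $I_0$ of this kind. For each of them, a prime model over $M_j\cup\{b_i:i\in I_0\}$ inside $N$ realizes $q|M_j$. These realizations are independent over $M_j$, so $\dim(q,N/M)>\mu$, a contradiction.
\end{proof}

The next lemma allows us to absorb an arbitrary tuple into a Morley sequence.

\begin{lemma}\label{L:Absorb}
Let $p$ be based on $M$ and let $b$ be a tuple. There are countable Morley sequences $J$ and $J'$ in $p$, over $M$ and $Mb$ respectively, such that:
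\begin{enumerate}
\item every Morley sequence in $p$ over $MJ$ is Morley over $MJb$;
\item $J\in M[bJ']$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p$ and $\tp(b/M)$ be based on a countable $A=\acl(A)\subseteq M$. A \emph{pair} consists of a countable set $A'\supseteq A$ with $A'\ind_Ab$ and a countable Morley sequence in $p$ over $A'$. Pairs are closed under unions of countable chains. So there is a pair $(A_1,J)$ such that $b\ind_{A_1J}A'Y$ for every larger pair $(A',Y)$.

Next consider the couples $(A_2,J')$ such that $A_2\supseteq A_1$, $(A_2,J)$ is a pair, and $J'$ is a countable Morley sequence in $p$ over $A_2b$. Choose one such that $J\ind_{A_2bJ'}A'Y$ for every larger couple $(A',Y)$. Applying an automorphism over $Ab$, we may assume that $A_2\subseteq M$ and $bJJ'\ind_{A_2}M$. Now (1) follows from the choice of $(A_1,J)$.

For (2), take $M'=M[bJ']$ inside $M[bJJ']$. As in the proof of Lemma \ref{L:Dom}, it suffices to show that $r=\tp(J/M')$ is orthogonal to $M$. If not, then by Lemma \ref{L:Dense} it is non-orthogonal to a type $q$ based on $M$, where either $q=p$ or $q\perp p$. Take $e\models q|M'$ forking with $J$ over $M'$. Then $e\ind_MbJ'$, but $e$ forks with $bJJ'$ over $M$. Hence $J$ forks with $A'e$ over $A_2bJ'$ for some countable $A'$ with $A_2\subseteq A'\subseteq M$ on which $q$ is based. If $q=p$, then $(A',J'e)$ is a larger couple. If $q\perp p$, then $e\ind_MJ$, and $(A'e,J')$ is a larger couple. Both are impossible.
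\end{proof}

\begin{prop}\label{P:Exhaust}
Let $p$ be based on $M\subseteq N$, with $\dim(p,N/M)$ uncountable. Then there are a piece $q$ of $p$ and a Morley sequence $I\subseteq N$ in $q$ over $M$ such that $q|MI\vdash q|N$.
\end{prop}
\begin{proof}
Let $\mu=\dim(p,N/M)$. The join of the pieces of dimension greater than $\mu$ is the product of a countable antichain of them. It has dimension greater than $\mu$ unless it is zero, so its complement $q$ is non-zero. All pieces of $q$ have dimension $\mu$. Take $M'$ for $q$ as in Lemma \ref{L:Bound}, dominated by $\{b_\alpha:\alpha<\mu\}\subseteq N$.

We build a prime chain $(M_\alpha)_{\alpha\le\mu}$ in $N$ with $M_0=M$, and increasing Morley sequences $I_\alpha\subseteq M_\alpha$ in $q$ over $M$, such that every Morley sequence in $q$ over $MI_\alpha$ is Morley over $M_\alpha$. At limits we take the union of the $I_\alpha$; the condition persists by finite character and domination.

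At stage $\alpha<\mu$, apply Lemma \ref{L:Absorb} to $q$, $M_\alpha$ and $b_\alpha$. By Lemma \ref{L:Gen}, the model $M_\alpha$ is dominated over $M$ by fewer than $\mu$ elements. So $N$ contains an infinite Morley sequence in $q$ over $M_\alpha b_\alpha$, and we may take $J'\subseteq N$. By isolation we may then take $J\subseteq N$. Put $M_{\alpha+1}=M_\alpha[b_\alpha J]$ and $I_{\alpha+1}=I_\alpha J$. If $Y$ is Morley over $MI_{\alpha+1}$, then $JY$ is Morley over $MI_\alpha$, hence over $M_\alpha$. So $Y$ is Morley over $M_\alpha Jb_\alpha$, and hence over $M_{\alpha+1}$.

Let $I=I_\mu$. A realization of $q|MI$ is independent from $\{b_\alpha:\alpha<\mu\}$ over $M$, hence from $M'$, and hence from $N$.
\end{proof}

\subsection{Making room}
Proposition \ref{P:Exhaust} requires uncountable dimension, and $\aleph_1$-saturation does not guarantee this over an uncountable model. We now arrange it by placing prime models carefully.

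Call a model \emph{slim} if it contains no indiscernible set of size $\aleph_2$. Equivalently, every non-algebraic type based on it has dimension $\aleph_1$ in it. The prime model over $\emptyset$ is slim.

\begin{lemma}\label{L:Slim}
Let $M$ be slim and let $J$ be an $M$-independent set of tuples. Suppose that each type is non-orthogonal to $\tp(c/M)$ for at most $\aleph_1$ many $c\in J$. Then $M[J]$ is slim.
\end{lemma}
\begin{proof}
Suppose that $\dim(r,M[J])\ge\aleph_2$. Passing to a piece, we may assume that either $r\perp M$ or $r$ is based on $M$. Choose a countable base $B\subseteq M[J]$ for $r$ with $B\ind_{B\cap M}M$, and a Morley sequence $K\subseteq M[J]$ in $r$ over $B$ of length $\omega_2$. We claim that $K$ becomes Morley over $MB$ after discarding $\aleph_1$ elements. If $r\perp M$ this is clear, since $\stp(M/B)$ is based on $M$.

So let $r$ be based on a countable $A=\acl(A)\subseteq M$. Take a Morley sequence $L\subseteq M$ in $r$ over $A$ of length $\omega_1$, and $M_0\subseteq M$ prime over $AL$. Every Morley sequence $Y$ in $r$ over $AL$ is Morley over $M_0$. Indeed, given a tuple $e$ in $M_0$, choose a countable $L_0\subseteq L$ such that $\tp(e/AL_0)\vdash\tp(e/AL)$ and $e\ind_{AL_0}L$. If $e$ forked with $LY$ over $AL_0$, an automorphism over $AL_0$ would move a finite witness into $L$. This would give a realization of $\tp(e/AL_0)$ which forks with $L$, which is impossible.

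As $M$ is slim, Lemma \ref{L:Bound} yields a model $M'\subseteq M$, dominated over $M_0$ by $\aleph_1$ elements, with $r\perp\tp(M/M')$. Discarding at most $\aleph_1$ elements at each step, we make $K$ Morley over $M_0$, then over $M'$ and hence over $M$, and then over $MB$. This proves the claim.

Choose $J_0\subseteq J$ of size at most $\aleph_1$ such that $B\ind_{MJ_0}J$ and $r\perp\tp(c/M)$ for all $c\in J\setminus J_0$. After discarding $\aleph_1$ further elements, $K$ is Morley over $MBJ_0$, and therefore over $MBJ$. This contradicts Fact \ref{F:Prime}(1).
\end{proof}

\begin{prop}\label{P:Room}
Let $M^-\subseteq N$ be slim and let $a$ be a tuple in $N$. Then there is a slim model $M\subseteq N$, prime over $M^-a$, such that $\dim(r,N/M)$ is uncountable for every non-algebraic $r\perp M^-$ based on $M$.

Likewise, every model $N$ contains a model $M$, prime over $\emptyset$, such that $\dim(r,N/M)$ is uncountable for every non-algebraic $r$ based on $M$.
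\end{prop}
\begin{proof}
Let $M=M^-[a]$, which is slim by Lemma \ref{L:Slim}. Let $\P$ be a maximal pairwise orthogonal family of non-algebraic types based on $M$ and orthogonal to $M^-$. Let $J$ consist of a Morley sequence over $M$ of length $\omega_1$ in each member of $\P$. Then $M^+=M[J]$ is slim, again by Lemma \ref{L:Slim}.

If $C\ind_{M^-}a$, then $C\ind_{M^-}M$, so $C\ind_MJ$ by orthogonality, and $C\ind_MM^+$. Thus $a$ dominates $M^+$ over $M^-$. By Fact \ref{F:Prime}(1) and (2), the model $M^+$ is prime over $M^-a$. So we may assume that $M^+\subseteq N$.

Finally, let $r\perp M^-$ be non-algebraic and based on $M$. By maximality of $\P$ and Corollary \ref{C:Base}, no piece of $r$ is orthogonal to $\P$. Hence $r$ is below the product of the countably many members of $\P$ which are non-orthogonal to it. So it has uncountable dimension in $M^+$ over $M$.

The second statement is proved in the same way, omitting the orthogonality to $M^-$, since every type over $\emptyset$ is isolated.
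\end{proof}

\section{The main gap}

Until Subsection \ref{S:Gap} we continue to assume that $T$ has NDOP.

\subsection{Depth}

\begin{defn}
A type $p$ \emph{supports} $r$ if there are a model $M$ on which $p$ is based and $a\models p|M$ such that $r\perp M$ and $r$ is based on some $M[a]$. By induction on $\alpha$, we say that $\dep(p)\le\alpha$ if every non-algebraic type supported by $p$ is non-orthogonal to a type $q$ with $\dep(q)\le\beta$ for some $\beta<\alpha$. The \emph{depth} $\dep(p)$ is the least such $\alpha$, or $\infty$ if there is none.

The theory is \emph{shallow} if the types of ordinal depth are dense, and \emph{deep} otherwise.
\end{defn}

For regular types in a superstable theory this is the usual depth. The ordinal depths form an initial segment of the ordinals, and there are at most $\cont$ types up to automorphism. So the least ordinal which is not a depth, denoted by $d(T)$, is smaller than $\cont^+$.

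\begin{lemma}\label{L:Depth}
\begin{enumerate}
\item If $p$ supports $r$ and is based on $M$, then some conjugate of $r$ is orthogonal to $M$ and based on $M[a]$, where $a\models p|M$.
\item If $q\le p$, then $\dep(q)\le\dep(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $p$ be based on a countable $A=\acl(A)\subseteq M$. Let $M'$ and $a$ witness that $p$ supports $r$, and let $B\ni a$ be a countable base for $r$ in $M'[a]$. Extending $M'$ independently from $B$, we may assume that $A\subseteq M'$. Choose a countable algebraically closed $A'$ with $A\subseteq A'\subseteq M'$ and $B\ind_{A'}M'$. Then $a$ dominates $B$ over $A'$, and $r\perp A'$. Now apply an automorphism over $A$ after which $A'\subseteq M$ and $B\ind_{A'}M$.

(2) Let $p,q$ be based on $M$ and let $r$ be non-algebraic and supported by $q$. By (1), we may assume that $r\perp M$ and that $r$ is based on $M[b]$, where $b\models q|M$. By Corollary \ref{C:Meet}(1), the model $M[b]$ lies in a prime model over $\bigcup_{i<\omega}M[a_i]$, for a Morley sequence $(a_i)$ in $p$ over $M$. By Fact \ref{F:NDOP} and Corollary \ref{C:Base}, some piece of $r$ is based on some $M[a_i]$. This piece is supported by $p$, and the inequality follows.
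\end{proof}

\subsection{Shallow theories}
A \emph{tree} is a set $S$ of finite sequences closed under initial segments, and $\eta^-$ is the predecessor of $\eta$. An increasing family of models $(M_\eta)_{\eta\in S}$ is an \emph{independent tree} if, for each $\xi\ne\emptyset$, the sets $\bigcup_{\zeta\ge\xi}M_\zeta$ and $\bigcup_{\zeta\not\ge\xi}M_\zeta$ are independent over $M_{\xi^-}$. For a subtree $S_0$ we put $M_{S_0}=\bigcup_{\eta\in S_0}M_\eta$.

\begin{lemma}\label{L:Tree}
If $(M_\eta)_{\eta\in S}$ is a well-founded independent tree, then every non-algebraic type $r$ based on a prime model over $M_S$ is non-orthogonal to some $M_\eta$.
\end{lemma}
\begin{proof}
We use induction on the rank of $S$, the case of a single node being trivial. By Fact \ref{F:Prime}(3), the given model is prime over a family of models $N_i$, independent over $M_\emptyset$, where $N_i$ is prime over the subtree starting at the $i$-th child of the root. By Fact \ref{F:NDOP} and Corollary \ref{C:Base}, some piece of $r$ is based on some $N_i$. The inductive hypothesis applies to this piece.
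\end{proof}

\begin{theorem}\label{T:Decomp}
Suppose that $T$ has NDOP and is shallow. Then every model $N$ is prime and minimal over a well-founded independent tree $(M_\eta)_{\eta\in S}$ of rank at most $d(T)$, in which $M_\emptyset$ is prime over $\emptyset$ and every other $M_\eta$ is prime over $M_{\eta^-}$ and a tuple. In particular $|M_\eta|\le\cont$ for all $\eta$.
\end{theorem}
\begin{proof}
We construct slim models $M_\eta\subseteq N$, each chosen by Proposition \ref{P:Room}, together with ordinals $d_\eta$. Put $d_\emptyset=d(T)$. For $\eta\neq\emptyset$, the model $M_\eta$ will be prime over $M_{\eta^-}a_\eta$, and $d_\eta=\dep(\tp(a_\eta/M_{\eta^-}))$.

Given $M_\eta$, call a non-algebraic type based on $M_\eta$ \emph{new} if it is orthogonal to $M_{\eta^-}$; at the root, all of them are new. Let $\P_\eta$ be a maximal pairwise orthogonal family of new types $q$ such that $\dep(q)<d_\eta$ and $q|M_\eta I_q\vdash q|N$ for some Morley sequence $I_q\subseteq N$ in $q$ over $M_\eta$. The tuples $a_\xi$ attached to the children $\xi$ of $\eta$ are the members of the $I_q$, for $q\in\P_\eta$. They are independent over $M_\eta$. Since $d_\xi<d_\eta$, the tree is well-founded, of rank at most $d(T)$.

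Every new type $r$ is non-orthogonal to some member of $\P_\eta$. Indeed, $r$ is non-orthogonal to a type of depth less than $d_\eta$, by shallowness if $\eta=\emptyset$ and by the definition of depth otherwise. By Lemma \ref{L:Depth}(2), it has a piece of depth less than $d_\eta$. This piece is new, so it has uncountable dimension in $N$ over $M_\eta$. By Proposition \ref{P:Exhaust}, if $r$ were orthogonal to $\P_\eta$, a smaller piece could be added to $\P_\eta$.

By induction on the rank of $\xi$, the tuple $a_\xi$ dominates $\bigcup_{\zeta\ge\xi}M_\zeta$ over $M_{\xi^-}$. For a set independent from $a_\xi$ over $M_{\xi^-}$ is independent from $M_\xi$, then from the children of $\xi$ by orthogonality, and then from everything they dominate. As siblings are independent, an induction on the length of $\xi$ shows that the tree is independent.

Let $N'\subseteq N$ be any prime model over $M_S$, and suppose that $b\in N\setminus N'$. By Lemma \ref{L:Tree}, there is a minimal $\eta$ such that $r=\tp(b/N')\not\perp M_\eta$. Some piece of $r$ is based on $M_\eta$, and it is new by minimality of $\eta$. Hence $r\not\perp q$ for some $q\in\P_\eta$. But $I_q\subseteq N'$, so $q|N'\vdash q|N$ and $q\perp r$, a contradiction. Thus $N=N'$, which proves both primeness and minimality.
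\end{proof}

\begin{cor}\label{C:Few}
If $T$ has NDOP and is shallow, then it has at most $\beth_{d(T)+1}(|\alpha|+\cont)$ models of size at most $\aleph_\alpha$, up to isomorphism.
\end{cor}
\begin{proof}
Let $\nu=|\alpha|+\cont$. Consider the independent trees of models of size at most $\cont$, with at most $\aleph_\alpha$ nodes and rank at most $\beta$, whose root extends a given set of size at most $\cont$. Let $f(\beta)$ be the supremum of the number of their isomorphism types over such a set. By stationarity, a tree is determined by its root, for which there are at most $2^\cont$ possibilities, and by the number of immediate subtrees of each isomorphism type over the root. Hence
$$f(\beta)\le2^\cont\cdot(|\alpha|+\aleph_0)^{\sum_{\gamma<\beta}f(\gamma)},$$
and $f(\beta)\le\beth_{\beta+1}(\nu)$ by induction. Now apply Theorem \ref{T:Decomp} and the uniqueness of prime models.
\end{proof}

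\subsection{Deep theories}
Without regular types, a tree can only be recovered from a model if every piece of each type in it contributes to the next level. This is condition $(*)$ below.

\begin{lemma}\label{L:Chain}
Suppose that $T$ has NDOP and is deep. Then there are models $M_n$ of size at most $\cont$ and non-algebraic types $p_n=\tp(a_n/M_n)$ such that $M_{n+1}=M_n[a_n]$, $p_{n+1}\perp M_n$, and
\begin{itemize}
\item[$(*)$] for every piece $t$ of $p_n$ there is a tuple $b$ with $\tp(b/M_n)\le t$ such that some piece of $p_{n+1}$ is based on some $M_n[b]$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\D$ be the family of non-algebraic types orthogonal to all types of ordinal depth. It is non-empty, and closed under pieces and countable products. A member of $\D$ has depth $\infty$, and so it supports a member of $\D$.

Fix $p\in\D$ based on $M$. Say that a type $r\perp M$ \emph{uses} a piece $t$ of $p$ if some piece of $r$ is based on some $M[b]$ with $\tp(b/M)\le t$. It suffices to find $a$, with $\tp(a/M)$ equivalent to $p$, and $r\in\D$ based on $M[a]$ and orthogonal to $M$, which uses every piece of $p$. Indeed, we can then repeat the construction with $r$ and $M[a]$, as the conditions on $p_{n+1}$ depend only on its class.

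Let $t_0$ be a piece of $p$. By Lemma \ref{L:Depth}(1), there is $r\in\D$, orthogonal to $M$ and based on $M[a]$, where $a\models t_0|M$. We claim that $t_0$ has a piece all of whose pieces are used by $r$. Otherwise $t_0$ is the join of a countable antichain of unused pieces $t_j$. By Corollary \ref{C:Meet}(1), the model $M[a]$ lies in a prime model over $\bigcup_jM[b_j]$, where $b_j\models t_j^{(\omega)}|M$. By Fact \ref{F:NDOP} and Corollary \ref{C:Base}, the type $r$ uses some $t_j$, a contradiction.

Consequently $p$ is the join of a countable antichain $(u_k)$ with the following property. For each $k$ there are $a_k'$ with $\tp(a'_k/M)\le p$, and $r_k\in\D$ based on $M[a_k']$ and orthogonal to $M$, such that $r_k$ uses every piece of $u_k$. Take the $a'_k$ and one further realization of $p|M$ to be independent over $M$, and let $a$ enumerate them. Then $a$ and $r=\bigotimes_kr_k$ are as required.
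\end{proof}

\begin{theorem}\label{T:Deep}
If $T$ has NDOP and is deep, then it has $2^\lambda$ non-isomorphic models of size $\lambda$ whenever $\lambda=\lambda^{\aleph_0}>\cont^+$.
\end{theorem}
\begin{proof}
Let $R_0$ be the tree with a single node. For $0<\alpha<\lambda$, let $R_\alpha$ consist of a root followed by $\lambda$ copies of $R_\beta$ for each $\beta<\alpha$. Let $K_\alpha$ consist of a root followed by $\cont^+$ copies of $R_\alpha$. For a non-empty $X\subseteq\lambda$, let $S_X$ consist of a root followed by $\lambda$ copies of $K_\alpha$ for each $\alpha\in X$.

Write $\mu(\eta)$ for the number of children of $\eta$ and $\rk(\eta)$ for its rank, and call $\eta$ \emph{inner} if it has children. Then
$$X=\{\alpha:\text{ some }\eta\in S_X\text{ has }\mu(\eta)=\cont^+\text{ and }\rk(\eta)=\alpha+1\}.$$
Moreover, a node having a child of a given rank has more than $\cont$ such children.

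For $S=S_X$, take an independent tree $(M_\eta)_{\eta\in S}$ in which every branch is a copy of an initial segment of the chain of Lemma \ref{L:Chain}. Let $p_\eta$ be the copy of $p_{|\eta|}$ based on $M_\eta$. Let $N_S$ be prime over $M_S$; it has size $\lambda$. If $\eta\not\le\nu$, then $M_\eta\ind_{M_{\eta^-}}M_\nu$ and so $p_\eta\perp M_\nu$. Thus the $p_\eta$ are pairwise orthogonal. Note also that a type orthogonal to $p_{\xi^-}$ is orthogonal to $\tp(M_\xi/M_{\xi^-})$.

\smallskip\noindent\emph{Claim 1. A non-algebraic type $r$ based on $N_S$ has dimension at most $\theta=\cont+\sum\{\mu(\eta):p_\eta\not\perp r\}$. In particular, for inner $\eta$, every piece of $p_\eta$ has dimension exactly $\mu(\eta)$.}

Let $B\subseteq N_S$ be a countable base for $r$. Choose a subtree $S_0$ of size at most $\theta$ which contains the children of every $\eta$ with $p_\eta\not\perp r$, and such that $B\ind_{M_{S_0}}M_S$. A Morley sequence in $r$ of length $\theta^+$ becomes Morley over $BM_{S_0}$ after discarding $\theta$ elements. Adding the remaining nodes one at a time, we see by orthogonality that it is Morley over $BM_S$. By Fact \ref{F:Prime}(1), it cannot lie in $N_S$. For the second statement, the children of $\eta$ give $\dim(p_\eta,N_S)\ge\mu(\eta)$. This proves the claim.

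\smallskip
Suppose now that $N_S\cong N_{S'}$, where $S'=S_{X'}$. We identify the two models and use primes for the second tree. By Claim 1, for each inner $\eta\in S$ there is an inner $\nu\in S'$ with $p_\eta\not\perp p'_\nu$. For any such pair, a common piece shows that $\mu(\eta)=\mu(\nu)$.

\smallskip\noindent\emph{Claim 2. If $\eta,\nu$ are inner and $p_\eta\not\perp p'_\nu$, then $\rk(\eta)=\rk(\nu)$.}

By symmetry, it is enough to show by induction on $\alpha$ that $\rk(\eta)\ge\alpha$ implies $\rk(\nu)\ge\alpha$. Only the case $\alpha=\beta+1$ with $\beta\ge1$ needs an argument. Let $t$ be a common piece of $p_\eta$ and $p'_\nu$. Choose a subtree $S_0'\ni\nu$ of size at most $\cont$ with $M_\eta\ind_{M'_{S_0'}}M'_{S'}$, and put $Y=M_\eta\cup M'_{S_0'}$. Since $|Y|\le\cont$, there is a child $\xi$ of $\eta$ with $\rk(\xi)\ge\beta$ and $M_\xi\ind_{M_\eta}Y$.

By $(*)$, there is a piece $r$ of $p_\xi$ based on a model $M^*=M_\eta[b]$ with $\tp(b/M_\eta)\le t$. Conjugating over $M_\xi$, we may assume that $M^*\ind_{M_\eta}Y$. The class of $r$ has dimension greater than $\cont$, so $r\not\perp p'_\zeta$ for some inner $\zeta\in S'$ by Claim 1.

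Suppose that $\zeta$ is not strictly above $\nu$. Every $\sigma\le\zeta$ outside $S_0'$ then has $\sigma^-\neq\nu$. So $\tp(M'_\sigma/M'_{\sigma^-})$ is orthogonal to $p'_\nu$, and hence to $\tp(b/M_\eta)$. Also $M'_\sigma\ind_{M'_{\sigma^-}}Y$. Going up the branch, we obtain $b\ind_{M_\eta}YM'_\zeta$, whence $M^*\ind_{M_\eta}M'_\zeta$. As $r\perp M_\eta$, this gives $r\perp M'_\zeta$, which is absurd.

Therefore $\zeta>\nu$. Since $p_\xi\not\perp p'_\zeta$, the inductive hypothesis gives $\rk(\zeta)\ge\beta$, and so $\rk(\nu)\ge\beta+1$. This proves the claim.

\smallskip
It follows that $X\subseteq X'$, and by symmetry $X=X'$. So the models $N_{S_X}$ are pairwise non-isomorphic.
\end{proof}

\subsection{The dichotomy}\label{S:Gap}
The remaining cases are due to Shelah \cite[Chapter VIII, \S3 and Chapter X, \S2]{Sh}.

\begin{fact}\label{F:Many}
If a countable complete theory is unstable, or is stable with DOP, then for every $\lambda=\lambda^{\aleph_0}>2^{\aleph_0}$ it has $2^\lambda$ non-isomorphic $\aleph_1$-saturated models of cardinality $\lambda$.
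\end{fact}

Putting together Theorem \ref{T:Decomp}, Corollary \ref{C:Few}, Theorem \ref{T:Deep} and Fact \ref{F:Many}, we obtain the main gap.

\begin{theorem}\label{T:Gap}
Let $T$ be a countable complete theory, and let $I_{\aleph_1}(\lambda,T)$ be the number of its $\aleph_1$-saturated models of cardinality $\lambda$, up to isomorphism.
\begin{enumerate}
\item If $T$ is stable, has NDOP and is shallow, then every $\aleph_1$-saturated model is $\aleph_1$-prime over an independent tree of $\aleph_1$-saturated models of size at most $2^{\aleph_0}$, of rank at most $d(T)<(2^{\aleph_0})^+$. For every $\alpha$,
$$I_{\aleph_1}(\aleph_\alpha,T)\le\beth_{d(T)+1}(|\alpha|+2^{\aleph_0}).$$
\item Otherwise, $I_{\aleph_1}(\lambda,T)=2^\lambda$ for every $\lambda=\lambda^{\aleph_0}>(2^{\aleph_0})^+$.
\end{enumerate}
\end{theorem}

Countability of the language is used in an essential way in Fact \ref{F:NDOP} and in the construction of Theorem \ref{T:Rigid}, which has no limit stages. Also, our bound on the depth is weaker than the one known for countable superstable theories. We therefore end with two questions.

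\begin{quest}
Does the main gap hold for the $|T|^+$-saturated models of an uncountable theory $T$?
\end{quest}

\begin{quest}
Is $d(T)$ countable for every countable shallow theory with NDOP?
\end{quest}

\end{document}
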